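\documentclass{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bj}{\mathbf j}
\newcommand{\bn}{\mathbf n}
\newcommand{\br}{\mathbf r}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\begin{document}

\title{A flat band in the spectrum of a periodic waveguide with a real-analytic surface.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a spectral band of the Dirichlet Laplacian in a three-dimensional periodic waveguide can shrink to a point even if the surface of the waveguide is real-analytic. This point is an isolated eigenvalue of infinite multiplicity. Thus analyticity of the surface does not guarantee absolute continuity of the spectrum.
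\end{abstract}

\section{Bands and eigenvalues of periodic waveguides}

\subsection{The periodic waveguide.}

Write $x=(y,z)\in\mathbb R^2\times\mathbb R$ and let $r,\theta$ be the polar coordinates of $y$. A smooth positive function $R(\theta,z)$ defines the tube
\[
\Pi[R]=\{x:\ r<R(\theta,z)\}.
\]
Suppose that $R$ has period $L$ in $z$, and let $A_\Pi$ be the operator $-\Delta$ in $\Pi=\Pi[R]$ with the Dirichlet condition. The Gel'fand transform decomposes $A_\Pi$ into operators $\mathcal A(\eta)$, $\eta\in[0,2\pi)$, which act in one cell on functions with $u(y,z+L)=e^{i\eta}u(y,z)$. Their eigenvalues $\Lambda_1(\eta)\le\Lambda_2(\eta)\le\dots$ are continuous in $\eta$. The spectrum of $A_\Pi$ is the union of the bands
\[
\Upsilon_p=\{\Lambda_p(\eta):\ \eta\in[0,2\pi)\}.
\]
It is purely absolutely continuous unless some number is an eigenvalue of all the $\mathcal A(\eta)$. Such a number, called a flat band, is an eigenvalue of $A_\Pi$ of infinite multiplicity (see \cite{Ku}).

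\subsection{Degenerate bands.}

Cardone, Nazarov and Perugia \cite{CNP} opened a gap between two bands by perturbing the surface of a cylinder. In a footnote they left undecided whether a band can reduce to a point. Absolute continuity for three-dimensional tubes is also raised as an open problem in \cite{BDE}. It is the waveguide counterpart of the conjecture on periodic elliptic operators with smooth coefficients \cite[Conjecture 6.13]{Ku}.

Flat bands have been excluded in many cases, mostly by the method of Thomas \cite{Th}. These include planar waveguides \cite{SW,SS}, waveguides with a mirror symmetry in $z$ \cite{Fr}, straight cylinders with a periodic potential \cite{KF}, and the bottom of the spectrum in thin curved tubes \cite{BDE}. They are absent for generic periodic coefficients \cite{FH}. They do occur for H\"older coefficients which violate unique continuation \cite{Fi}, and on coverings of nontrivial circle bundles \cite{KOS}. Neither mechanism is available for the Laplacian in a Euclidean tube.

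\subsection{The aim and the method.}

Our aim is to construct a flat band in a tube $\Pi[R]$ with a \emph{real-analytic} periodic function $R$ (Theorem \ref{main}). Both the equation and the surface are then analytic. There are three steps.

First, we find a slightly corrugated piece of tube, the \emph{amplifier}, along which the decay rate $\tau$ of an evanescent wave is multiplied by a factor $q>1$. The wave is made exact by tuning the surface at frequencies of order $\tau$. In different periods these frequencies are far apart, so one periodic surface can serve all periods.

Second, it suffices to control the wave as $z\to+\infty$. Reciprocity takes care of the other end.

Third, the tuning is done on a surface shifted into the complex domain, with frequencies confined to a half-plane. Finite smoothness on the shifted surface then means exponential decay of the Fourier coefficients on the real one.

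Several tools come from earlier work. Fast decay through a growing transverse frequency goes back to Pli\'s and Meshkov \cite{Pl,Me}; see \cite{KLP} for double exponential decay in a cylinder with nonperiodic $C^1$ coefficients. We use Carleman estimates \cite{Ho,LR} and their dual form with partial boundary data \cite{BU,KSU}, Alinhac's good unknown \cite{Al}, and complex scaling \cite{AC}. Keeping an eigenvalue in place by finitely many shape parameters follows Nazarov \cite{Na}.

\section{Collapsing a band in a periodic waveguide}

\subsection{Perturbations of the surface.}

Let $\Gamma$ be the surface of a smooth reference tube. We identify its points with $x'=(\theta,z)$. Let $\bn$ be the inward unit normal, $t$ the distance to $\Gamma$, and $\nabla'$ the tangential gradient. Dot products are bilinear, also for complex vectors. The pairing of a covector $\xi$ with a vector $Y$ in the coordinates $x'$ is written $\xi Y$.

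Let $\bj:\Gamma\to\mathbb C^3$ be close to the identity, and let $\bn_\bj$ be its unit normal close to $\bn$. Extend $\bj$ to the tube by
\[
\Psi(x)=x+\vartheta_0(x)\big(\bj(x')-x'+t(\bn_\bj-\bn)\big),\qquad x=x'+t\bn,
\]
where $\vartheta_0$ is a fixed cut-off function equal to $1$ near $\Gamma$ and supported in a thin collar. The pull-back of $\Delta+\lambda$ is
\begin{equation}\label{P}
Pv=\mathcal J^{-1}\dv(\mathcal JG\nabla v)+\lambda v,\qquad G=(D\Psi^\top D\Psi)^{-1},\quad\mathcal J=\det D\Psi .
\end{equation}
Its coefficients depend analytically on the derivatives of $\bj$ up to order three, and $G\bn=\bn$ on $\Gamma$. If $u$ is a holomorphic solution of $(\Delta+\lambda)u=0$, then $P(u\circ\Psi)=0$. A variation $\dot\Psi$ of $\Psi$ changes $P$ by $\dot P$, where
\begin{equation}\label{good}
\dot Pv+P(Zv)=Z(Pv),\qquad Z=\big((D\Psi)^{-1}\dot\Psi\big)\cdot\nabla .
\end{equation}
For real maps this is the chain rule. It is a rational identity in the derivatives, so it also holds for complex maps.

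\subsection{The amplifier.}

We call a real function $w$ \emph{pseudoconvex} if $\nabla w\neq0$ and
\[
w''(e,e)+w''(e',e')>0\quad\text{for }e=\nabla w/|\nabla w|\text{ and all unit vectors }e'\perp e .
\]
On $\Gamma$ we put $b=\partial_tw$ and, with the principal square root,
\[
\mathcal E(x')=\Big\{\xi\in T^*_{x'}\Gamma:\ \Re\sqrt{(\xi-i\nabla'w)\cdot(\xi-i\nabla'w)}\le|b|\Big\}.
\]
A boundary datum $e^{\tau(w+i\xi x')}$ generates two local solutions. For $\xi$ outside the compact set $\mathcal E$, one of them falls below $e^{\tau w}$ inside the tube and the other rises above it.

\begin{lemma}\label{amp}
There are a number $L_Q$, a smooth function $R_Q$ with $|R_Q-1|<1/10$ which equals $1$ for $z\le4$ and $z\ge L_Q-1$, and a smooth function $w$ near the closure of $Q=\Pi[R_Q]\cap\{0<z<L_Q+3\}$ with the following properties.
\begin{enumerate}
\item[(a)] $w$ is pseudoconvex and $|\nabla w+e_3|<1/100$.
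\item[(b)] For some $q>1$ and $c_0$, the function $w(x+L_Qe_3)-qw(x)-c_0$ is positive on $\overline Q$ for $0\le z\le1$ and negative for $2\le z\le3$.
\item[(c)] There are finitely many disjoint slabs $\overline Q\cap\{z\in I_k\}$, with closed intervals $I_k\subset(4,L_Q-1)$, and a function $\Phi$ holomorphic in a complex neighbourhood of them, with $\nabla\Phi\cdot\nabla\Phi=0$. For $0\le\lambda\le2$ and large $\tau$, the equation $(\Delta+\lambda)u=0$ has holomorphic solutions $u_\tau$ in this neighbourhood such that $|u_\tau e^{-\tau\Phi}|$ is bounded above and below uniformly.
\item[(d)] $\Re\Phi<w$ on the end cross-sections of the slabs. On their lateral surface $\Re\Phi\le w$, with equality exactly on a finite union $D$ of disjoint closed rectangles $D_l$ in the coordinates $x'$. The function $R_Q$ is real-analytic near $D$.
\item[(e)] $b>0$ outside the interior of $D$, and $\Re\partial_t\Phi>|b|$ on $D$. There are unit vectors $Y_l$ such that
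\[
(\xi-\nabla'\Im\Phi)Y_l<0\quad\text{for }x'\in D_l,\ \xi\in\mathcal E(x').
\]
\end{enumerate}
\end{lemma}

The lemma is proved in \S3. Property (b) expresses the amplification. The last inequality in (e) will give the analyticity.

\subsection{The resonator.}\label{sres}

Let $M_1<M_2\le\dots$ be the Dirichlet eigenvalues of the unit disc, so that $M_1>5.7$, and put $\mu_j=\sqrt{M_j-\lambda}$.

\begin{lemma}\label{res}
For every $\mu_*>0$ there are a smooth $R_\bullet>0$ equal to $1$ for $|z|\ge z_0$, a number $\lambda\in(0,2)$ and an index $J$ with $\mu_{J+1}>\max(\mu_J,\mu_*)$ such that $\lambda$ is a simple eigenvalue of the Dirichlet Laplacian in $\Omega=\Pi[R_\bullet]$, and its eigenfunction $U$ is $O(e^{-\mu_{J+1}z})$ as $z\to+\infty$.
\end{lemma}

\pf Fix a large integer $m$. Start with a tube of revolution whose bulge is so large that the lowest eigenvalue $\lambda_0$ on functions $a(r,z)\sin m\theta$ is less than $1$. It is simple in this class; call its eigenfunction $U_0$. Higher angular harmonics have larger eigenvalues. Hence the whole eigenspace $\mathcal H$ of $\lambda_0$, which is finite-dimensional because $\lambda_0<M_1$, consists of trigonometric polynomials in $\theta$ of degree at most $m$.

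Take a ring on the surface and the $2m$ segments $\theta=k\pi/m$ in it. If $W\in\mathcal H$ and $\partial_tW$ vanishes on these segments, then on the ring $\partial_tW$ contains only the harmonic $\sin m\theta$. By unique continuation $W$ is a multiple of $U_0$.

Let $h\ge0$ have integral $1$, be concentrated near the segments, and be even under the reflections in the planes $\theta=k\pi/m$. The form $\int h(\partial_tW)^2$ on $\mathcal H$ has the eigenvector $U_0$, by symmetry. If $h$ is concentrated enough, the corresponding eigenvalue is near zero and the others are not. By Hadamard's formula and analytic perturbation theory \cite[Ch.~VII]{Ka}, a small normal displacement proportional to $h$ splits off a simple eigenvalue $\lambda$ whose eigenfunction is odd under the reflections. In the outlets this eigenfunction contains only the harmonics $\sin km\theta$. Let $M_{J+1}$ be the first occurrence in the list of the lowest disc eigenvalue with angular number $m$. It tends to infinity with $m$. \qed

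Fix $x_0\in\Omega$ with $U(x_0)\ne0$ and a smooth radial bump $\Xi\ge0$ in a small ball about $x_0$, and normalize $U$ by $(U,\Xi)=1$. The collar is taken disjoint from this ball. For solutions of $(\Delta+\lambda)u=0$ in the ball, $(u,\Xi)$ is a fixed nonzero multiple of $u(x_0)$. The Fredholm operator $-\Delta-\lambda+(\cdot,\Xi)\Xi$ in $\Omega$ is invertible. Indeed, pairing with $U$ shows that an element of its kernel is orthogonal to $\Xi$; it is then a multiple of $U$, and hence zero.

Choose $\mu_J<\mu<\mu'<\mu_{J+1}$. Let $\mathcal V^k$ be the space $H^k$ with the weight $e^{\mu'\max(z,0)}$, the Dirichlet condition being included for $k=2$. The operator $\Delta+\lambda:\mathcal V^2\to\mathcal V^0$ is Fredholm of index $-J$, since the index is zero without weight and drops by one at each of $\mu_1,\dots,\mu_J$ (see \cite{NP}). Its kernel is spanned by $U$. Its cokernel is therefore a $(J+1)$-dimensional space of solutions $W$ of the homogeneous Dirichlet problem.

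By unique continuation, the products $\partial_tU\,\partial_tW$ on $\partial\Omega\cap\{|z|<z_0\}$ also form a space of dimension $J+1$. Choose smooth functions $h_0,\dots,h_J$, supported in this part of the surface, whose normal displacements pair with this space nondegenerately. Put $R_\sigma=R_\bullet+\sum\sigma_ih_i$ for $\sigma\in\mathbb R^{J+1}$. Let $P_\sigma$ be the operator (\ref{P}) for $\Pi[R_\sigma]$ and $\mathsf f_i=\partial_{\sigma_i}P_\sigma U|_{\sigma=0}$. By (\ref{good}) and Green's formula, $(\mathsf f_i,W)$ is the pairing just mentioned. Hence
\begin{equation}\label{iso}
\mathcal V^2\times\mathbb R^{J+1}\ni(v,c)\longmapsto\Big(P_\sigma v-\sum c_i\mathsf f_i,\ (v,\Xi)\Big)\in\mathcal V^0\times\mathbb R
\end{equation}
is an isomorphism for small $\sigma$, and the preimage of $(0,1)$ has $c=\sigma+O(|\sigma|^2)$. We take $\sigma_0$ so small that, for $|\sigma|\le\sigma_0$, this preimage satisfies $|c-\sigma|\le\sigma_0/4$ and $-P_\sigma+(\cdot,\Xi)\Xi$ remains invertible.

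\subsection{The main result on the trapped wave.}

One period of our waveguide is a small perturbation of a resonator, with long straight outlets, followed by many amplifiers. Put $\Xi_k(x)=\Xi(x-kLe_3)$.

\begin{theorem}\label{tech}
There are an $L$-periodic real-analytic function $R>0$, a number $\lambda$ and a real function $\Xi\in C_0^\infty(\Pi)$, $\Pi=\Pi[R]$, supported in one cell, such that
\[
B=A_\Pi-\lambda+\sum_{k\in\mathbb Z}(\cdot,\Xi_k)\Xi_k
\]
has a bounded inverse in $L^2(\Pi)$ and $u=B^{-1}\Xi_0$ satisfies
\begin{equation}\label{half}
(u,\Xi_0)=1,\qquad(u,\Xi_k)=0\quad\text{for }k\ge1 .
\end{equation}
Moreover, $\|u;L^2(\Pi\cap\{z>kL\})\|\le C\exp(-ce^{ck})$ for $k\ge1$, with some $c>0$.
\end{theorem}

The approximate solutions needed for this theorem are built in \S3, and the proof is completed in \S4.

\subsection{Detecting the flat band.}

The operator $B$ is real, self-adjoint and periodic. Hence, for $k\ge1$,
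\[
(u,\Xi_{-k})=(B^{-1}\Xi_0,\Xi_{-k})=(B^{-1}\Xi_k,\Xi_0)=(\Xi_k,u)=0 .
\]
The equation $Bu=\Xi_0$ now reduces to $A_\Pi u=\lambda u$.

Since $(u,\Xi_k)=\delta_{k,0}$, the Gel'fand transform of $u$ is nonzero for almost every $\eta$. By continuity, $\lambda$ is an eigenvalue of every $\mathcal A(\eta)$. The fibres of $B$ differ from $\mathcal A(\eta)-\lambda$ by operators of rank one. So $\mathcal A(\eta)$ has at most one eigenvalue, counted with multiplicity, at a distance less than $\|B^{-1}\|^{-1}$ from $\lambda$. This eigenvalue is $\lambda$ itself, and by continuity its number does not depend on $\eta$. We arrive at the main result.

\begin{theorem}\label{main}
There is a periodic waveguide $\Pi=\{r<R(\theta,z)\}\subset\mathbb R^3$, with $R$ positive and real-analytic, for which one band $\Upsilon_p$ of the Dirichlet Laplacian is a single point $\lambda$. This point is isolated in the spectrum and is an eigenvalue of infinite multiplicity. It has an eigenfunction which decays double exponentially as $z\to+\infty$.
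\end{theorem}

\begin{remark}\rm
The period is very long, and the resonator is not a small perturbation of the cylinder. We make no claim about tubes of constant cross-section, the Neumann problem, or domains periodic in several directions.
\end{remark}

\section{The asymptotic analysis}

\subsection{The beams.}

We begin the proof of Lemma \ref{amp}. For small $\delta,\varepsilon>0$ put
\[
\mathsf p(v)=v-\delta v^2-2,\qquad f(\zeta)=\mathsf p(1-\zeta^2),
\]
\[
\Theta(y,\zeta)=iy_1\sqrt{1+\varepsilon^4f'(\zeta)^2}+\varepsilon^2\big(f(\zeta)+(y_2-\zeta)f'(\zeta)\big).
\]
The function $\Theta$ is affine in $y$ and $\nabla_y\Theta\cdot\nabla_y\Theta=-1$. Therefore
\[
u_\tau(x)=\tau^{1/2}e^{-\tau z}\int_{-3i}^{3i}\exp\big(\sqrt{\tau^2+\lambda}\,\Theta(y,\zeta)\big)\,d\zeta
\]
is an entire solution of $(\Delta+\lambda)u=0$.

For $\delta=\varepsilon=0$ the function $\varepsilon^{-2}(\Theta-iy_1)$ becomes $-1-y_2^2+(\zeta-y_2)^2$. If $|y|\le2$, its real part decreases quadratically along the segments from the saddle point $y_2$ to $\pm3i$. This persists, with a nearby saddle point $\zeta_c(y)$, for small $\delta,\varepsilon$ and for $y$ in a complex neighbourhood of the disc. Fix such a $\delta\le1/24$. The saddle point method gives the properties in (c) with
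\begin{equation}\label{Phi}
\Phi=-z+\Theta(y,\zeta_c(y))=-z+iy_1+\varepsilon^2f(y_2)+O(\varepsilon^4).
\end{equation}
The remainder is independent of $z$ and may be differentiated in $y$.

\subsection{The profile of the amplifier.}

Fix an integer $I\ge2/\delta$. For $k=1,\dots,4I$ rotate the $y$-plane through the angle $\theta_k=\pi k/(4I)$. Let $\Phi_k,f_k,g_k,m_k$ be the rotated versions of
\[
\Phi,\qquad f(y_2),\qquad\mathsf p(y_1^2),\qquad1-\delta(1+y_1^2-y_2^2).
\]
For $|y|\le2$ the function $g_k$ is convex, $f_k\le-1$, and $g_k-f_k=m_k(|y|^2-1)$. On the unit circle, with $\omega=\theta-\theta_k$, we have $m_k=1-2\delta\cos^2\omega$ and $\partial_rg_k=2m_k\cos^2\omega$. Thus
\begin{equation}\label{gain}
\sum_k(m_k-\partial_rg_k)=\sum_k\big(\delta\cos^22\omega-(1-\delta)\cos2\omega\big)=2\delta I\ge4 .
\end{equation}
This positivity is the source of the amplification.

We use the slow variable $s=\varepsilon z\in[0,s_*]$, where $s_*=4I+2$, and put $\gamma=1/(10s_*)$. Fix $d>0$ so small that the sets $\{|\cos(\theta-\theta_k)|\le d\}$ are disjoint. A small number $d'$, depending only on $\gamma$ and $d$, will be specified below.

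Choose $\alpha_k\in C_0^\infty(k,k+1)$ and $\beta_k(\theta,s)$, with values in $[0,1]$, as follows. The function $\beta_k$ is supported in the interior of finitely many disjoint closed rectangles on which $\alpha_k=1$ and $|\cos\omega|\ge d$, and whose width in $\theta$ is at most $d'$. These are the rectangles $D_l$. The gaps between them, other than those where $|\cos\omega|$ is small, are made thin and are placed at different angles for different $k$. We can thus arrange that, for every $\theta$ and all but two values of $k$, we have $\beta_k(\theta,s)=1$ on $(k,k+1)$ outside a set of length $1/(20I)$. By (\ref{gain}), on the unit circle
\[
\mathcal G(\theta):=\sum_k\int(\beta_km_k-\alpha_k\partial_rg_k)\,ds\ge1 .
\]

Take a smooth $p(s)$ with $p=0$ on $[1,s_*-1]$, $p''=-3\gamma$ near $0$ and $s_*$, and $p'(s_*)-p'(0)=1/2$. Take $\alpha_0\ge0$ in $C_0^\infty(0,1)$ with integral $1$. Put
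\begin{align*}
g(y,s)&=\sum_{k\ge1}\alpha_kg_k+(\gamma+p''/2)(|y|^2-1),\\
V(\theta,s)&=-\partial_rg-\gamma+\sum_{k\ge1}\beta_km_k-\alpha_0\,(\mathcal G-3\gamma s_*-1/2)\qquad(r=1).
\end{align*}
The last bracket is positive. The function $V$ vanishes near $s=0$ and $s=s_*$, and $\int_0^{s_*}V\,ds=0$. So $V=\partial_s\rho$, where $\rho$ vanishes near both ends. We modify $\rho$ away from the ends to make it real-analytic for $1\le s\le s_*-1$, changing $V=\partial_s\rho$ by less than $\gamma/2$.

On the unit circle define $b_0=-(V+\partial_rg)$ and, over the rectangles of the $k$-th group, $a_0=-(V+\partial_rf_k)=b_0+2m_k+2\gamma$. Then
\begin{equation}\label{ab}
b_0\ge\gamma/2\ \text{ where all }\beta_k=0;\qquad|b_0|\le m_k,\quad a_0\ge m_k+2\gamma\ \text{ on the rectangles}.
\end{equation}

Now let $L_Q+3=s_*/\varepsilon$ and $R_Q=1+\varepsilon\rho(\theta,\varepsilon z)$. Let $\varrho=|y|^2-1-\chi(r)(R_Q^2-1)$, where $\chi=0$ near $0$ and $\chi=1$ near $1$, so that $\varrho=0$ on $\Gamma$. Set
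\[
w=-z-p(\varepsilon z)+\sum_{k\ge1}\alpha_k\big(\Re\Phi_k+z+\varepsilon^2m_k\varrho\big)+\varepsilon^2(\gamma+p''/2)\varrho .
\]
Then $w=-z-p(s)+\varepsilon^2(g+o(1))$ as $\varepsilon\to0$, with all derivatives in $(y,s)$. We choose $I_k$ so that $\varepsilon I_k\subset(k,k+1)$ contains $\operatorname{supp}\alpha_k$ in its interior, and we put $\Phi=\Phi_k$ on the $k$-th slab. It remains to verify the lemma for small $\varepsilon$.

(a) We have $w''(e,e)+w''(e',e')=\varepsilon^2\big(-p''+g''_{yy}(e',e')+o(1)\big)\ge\varepsilon^2(2\gamma+o(1))$.

(b) With $q=1+\varepsilon/4$, for $0\le z\le3$ we have $w(x+L_Qe_3)-qw(x)=\text{const}-\varepsilon z/4+O(\varepsilon^2)$.

(d) On $\Gamma$ we have $w-\Re\Phi_k=-(1-\alpha_k)(\Re\Phi_k+z)\ge0$, with equality where $\alpha_k=1$. At the ends of the slabs $w+z\ge-2\gamma\varepsilon^2$, whereas $\Re\Phi_k+z\le\varepsilon^2(-1+o(1))$.

(e) We have $b=\varepsilon^2(b_0+o(1))$ and $\Re\partial_t\Phi=\varepsilon^2(a_0+o(1))$. So the first two claims follow from (\ref{ab}). Squaring the inequality which defines $\mathcal E$ gives
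\[
|\xi|\le|\nabla w|,\qquad(\xi\cdot\nabla'w)^2\le b^2(|\nabla w|^2-|\xi|^2)\qquad(\xi\in\mathcal E).
\]
Write $\xi=(\xi_\theta,\varepsilon^2\xi')$ and $\kappa(\xi)=\xi'-\xi_\theta\,\partial_\theta f_k$. On the rectangles these inequalities give $\xi_\theta^2+\kappa^2/m_k^2\le1+o(1)$. Hence the linear functional
\[
\ell_\theta(\xi)=-\xi_\theta\sin\omega-m_k^{-1}\kappa(\xi)\cos\omega
\]
is at most $1+o(1)$ on $\mathcal E$. By (\ref{Phi}), the covector $\nabla'\Im\Phi$ has, up to $o(1)$, the components $\xi_\theta=-\sin\omega$ and $\xi'=V\cos\omega$. For it $\kappa=-a_0\cos\omega$, and $\ell_\theta$ takes the value
\[
\sin^2\omega+(a_0/m_k)\cos^2\omega\ge1+2\gamma d^2 .
\]
All these covectors are bounded in the variables $(\xi_\theta,\xi')$ by an absolute constant. So, if $d'$ is small in terms of $\gamma d^2$, the functional $\ell_\theta$ taken at one point of $D_l$ gives a strict separation on all of $D_l$. It defines $Y_l$.

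Finally, fix $\varepsilon$ and add to $w$ a tiny multiple of a smooth nonnegative function whose zero set on $\Gamma$ is $D$. All strict inequalities persist, and equality in (d) now holds exactly on $D$. Lemma \ref{amp} is proved, and the auxiliary notation of its proof will not be used again.

\subsection{Complex perturbations of the amplifier.}

By (e) and compactness, there are slightly larger disjoint rectangles $D_l^+$ and constants $c_1,c_2>0$ such that
\begin{equation}\label{ell}
\Re\sqrt{-(\nabla'\Phi+i\xi)\cdot(\nabla'\Phi+i\xi)}\ge|b|+c_2(1+|\xi|)\quad\text{on }D_l^+\text{ for }\xi\notin\mathcal Z_l,
\end{equation}
where
\[
\mathcal Z_l=\{\xi:\ \xi Y_l<-c_1,\ |\xi|<1/c_1\}.
\]
We also put $\mathcal Z_l^+=\{\xi:\ \xi Y_l\le-c_1/2,\ |\xi|\le2/c_1\}$. Fix cut-off functions
\begin{itemize}
\item $\chi_l$, supported inside $D_l$, with $\sum\chi_l=1$ near $\{b\le0\}$;
\item $\chi_l^+$, supported inside $D_l^+$ and equal to $1$ near $D_l$;
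\item $\vartheta(z)$, supported inside the slabs and equal to $1$ near all $D_l^+$ and near $\{\Re\Phi\ge w\}$.
\end{itemize}
We regard each $D_l^+$ as a subset of one large fixed torus and use Fourier series on that torus.

Let $H=(H_l)$, where $H_l=\sum_{|\xi|\ge1}\widehat H_l(\xi)e^{i\xi x'}$ and $|\widehat H_l(\xi)|\le|\xi|^{-100}$. We call a pair $(\bj,H)$ \emph{admissible} if
\[
\|\bj-\mathrm{id};C^{10}\|\le\varepsilon_0,\qquad\bj=\bj_l+H_l\br_l\quad\text{on }D_l^+ .
\]
Here all derivatives of $\bj_l$ and $\br_l$ obey fixed bounds, and $\br_l$ is within $\varepsilon_0$ of the radial unit vector. The small number $\varepsilon_0$ depends only on the amplifier. All estimates below hold for large $\tau$, uniformly over admissible pairs and $\lambda\in[0,2]$.

For an admissible pair we replace $w$ by
\[
w+\vartheta\,(\Re\Phi\circ\Psi-\Re\Phi)
\]
and keep the letters $w$ and $b$. This is a small change in $C^9$. It preserves pseudoconvexity and the positivity of $b$ outside $\{\sum\chi_l=1\}$. The inequalities and the equality in (d) now hold for $\Re\Phi\circ\Psi$. We use the norms
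\[
\|v\|_k=\|e^{-\tau w}v;H^k(Q)\|,\qquad\|v\|_{3/2}=\|e^{-\tau w}v;H^{3/2}(\Gamma)\| .
\]

Let $H_l^\sharp$ be the part of $H_l$ with $|\xi|>\tau^{3/4}$. Then
\begin{equation}\label{sharp}
\|H_l^\sharp;C^3\|\le\sum_{|\xi|>\tau^{3/4}}C|\xi|^3|\widehat H_l(\xi)|\le\tau^{-70}.
\end{equation}
Over $D_l^+$ put $\bj^\flat=\bj-H_l^\sharp\br_l$, and define $\Psi^\flat$, $P^\flat$ and $\Phi^\flat=\Phi\circ\Psi^\flat$ accordingly. Let $\mathcal S$ be the class of functions with $|\partial^\alpha a|\le C_\alpha\tau^{3|\alpha|/4}$ for all $\alpha$. The coefficients of $P^\flat$, the gradient of $\Phi^\flat$ and the amplitude $e^{-\tau\Phi^\flat}u_\tau\circ\Psi^\flat$ belong to $\mathcal S$. The coefficients of $P-P^\flat$ are $O(\tau^{-70})$. On $D_l^+$ we have $\tau\Re\Phi^\flat\le\tau w+1$, and on $D_l$ we have $\tau|\Re\Phi^\flat-w|\le1$.

\subsection{The boundary layer.}

\begin{lemma}\label{layer}
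Let $\xi\notin\tau\mathcal Z_l$ and $K=\tau+|\xi|$, and let $a\in\mathcal S$ be supported in $\operatorname{supp}\chi_l^+$. There is a smooth $v_\xi$, supported in the collar over $\operatorname{supp}a$, such that $v_\xi=ae^{\tau\Phi^\flat+i\xi x'}$ on $\Gamma$ and, for $|\alpha|\le3$,
\[
|\partial^\alpha v_\xi|\le CK^{|\alpha|}e^{\tau w},\qquad|\partial^\alpha P^\flat v_\xi|\le CK^{2+|\alpha|}\tau^{-300}e^{\tau w}.
\]
In particular $\|Pv_\xi\|_0\le CK^2\tau^{-70}$. On $\Gamma$ we have $\partial_tv_\xi=(\rho a+K\tau^{-1/4}a_1)e^{\tau\Phi^\flat+i\xi x'}$, where $a_1,\rho/K\in\mathcal S$ and $\Re\rho\le-\tau|b|-c_2K/2$.
\end{lemma}

\pf Let $\phi(x')=\tau\Phi^\flat|_\Gamma+i\xi x'$ and $\rho=-\sqrt{-G^\flat\nabla'\phi\cdot\nabla'\phi}$. The properties of $\rho$ follow from (\ref{ell}) for small $\varepsilon_0$. In a fixed thin collar they give
\[
|e^{\phi+t\rho}|\le Ce^{\tau w-c_2Kt/4}.
\]
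Consider polynomials $A$ in the stretched variable $\hat t=Kt$ whose coefficients are functions of $(x',t)$ in $\mathcal S$. Since $G^\flat\bn=\bn$ on $\Gamma$,
\[
e^{-\phi-t\rho}P^\flat(e^{\phi+t\rho}A)=K^2(\mathcal L+\tau^{-1/4}\mathcal K)A,\qquad\mathcal L=\partial_{\hat t}^2+2K^{-1}\rho\,\partial_{\hat t},
\]
where $\mathcal K$ preserves this class of polynomials. Indeed, differentiating a coefficient costs $\tau^{3/4}\le K\tau^{-1/4}$, and replacing a coefficient of $P^\flat$ by its value at $t=0$ produces the factor $t=\hat t/K$.

Since $|\rho|\ge c_2K/2$, the operator $\mathcal L$ maps polynomials vanishing at $\hat t=0$ bijectively onto all polynomials. Take
\[
A=\sum_{k<1200}(-\tau^{-1/4}\mathcal L^{-1}\mathcal K)^ka
\]
and multiply $e^{\phi+t\rho}A$ by a cut-off function of $t$. The powers of $\hat t$ and the cut-off errors are absorbed by $e^{-c_2Kt/4}$. \qed

\subsection{The approximate solution.}

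Let $H_{l,\tau}$ be the part of $H_l$ with frequencies in $\tau\mathcal Z_l^+$.

\begin{lemma}\label{as}
There is a function $u^{as}\in H^2(Q)$, vanishing outside the slabs, such that
\[
\|Pu^{as}\|_0+\Big\|u^{as}-\sum_l\chi_l^+H_{l,\tau}\mathcal N_l\Big\|_{3/2}\le C\tau^{-130}.
\]
Here $\mathcal N_l=\tau n_le^{\tau\Phi^\flat}$ with $n_l\in\mathcal S$, and $|n_l|\ge c>0$ on $D_l$.
\end{lemma}

\pf The incident wave is $u^{in}=\vartheta\,u_\tau\circ\Psi$. It is much larger than $e^{\tau w}$ inside the tube. However, $Pu^{in}$ is supported where $\nabla\vartheta\ne0$, so $\|Pu^{in}\|_0$ is exponentially small by (d). The trace of $u^{in}$ is also exponentially small relative to $e^{\tau w}$ outside any fixed neighbourhood of $D$.

We now work over one rectangle and omit $l$. Lemma \ref{layer} with $\xi=0$ gives a reflected wave $v_0$ with trace $-\chi^+u_\tau\circ\Psi^\flat$. Let $Z$ be the vector field in (\ref{good}) for the variation $H^\sharp\br$ of $\bj^\flat$. By (\ref{good}),
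\[
P(v_0+Zv_0)=P^\flat v_0+ZP^\flat v_0+\dot PZv_0+(P-P^\flat-\dot P)(v_0+Zv_0).
\]
The last two terms are at least quadratic in $H^\sharp$. By (\ref{sharp}) and Lemma \ref{layer}, the right-hand side is $O(\tau^{-130})$ in the norm $\|\cdot\|_0$.

On $\Gamma$ we have $Z=H^\sharp Z_0$ with $Z_0=((D\Psi^\flat)^{-1}\br)\cdot\nabla$. Put $\mathcal N=Z_0(u_\tau\circ\Psi^\flat+v_0)$. Taylor's formula for $u_\tau(\bj^\flat+H^\sharp\br)$ shows that the trace of $u^{in}+v_0+Zv_0$ is $\chi^+H^\sharp\mathcal N$, up to $O(\tau^{-130})$ in the norm $\|\cdot\|_{3/2}$.

Near $D$ the function $u_\tau\circ\Psi^\flat+v_0$ vanishes on $\Gamma$. Hence there
\[
\mathcal N=(Z_0t)\big(\tau\partial_t\Phi^\flat-\rho+O(\tau^{3/4})\big)\,u_\tau\circ\Psi^\flat .
\]
The field $Z_0$ is transversal to $\Gamma$, and $\Re(\tau\partial_t\Phi^\flat-\rho)\ge c\tau$ by (e). This gives the lower bound for $n$.

All frequencies of $H^\sharp-H_\tau$ lie outside $\tau\mathcal Z$. We remove their contribution to the trace by subtracting $\tau\sum\widehat H(\xi)v_\xi$, where the sum runs over these frequencies and $v_\xi$ has the amplitude $\chi^+n$. The new discrepancy in the equation is at most
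\[
C\tau^{-69}\sum_{|\xi|>\tau^{3/4}}|\xi|^{-100}(\tau+|\xi|)^2\le C\tau^{-130}.
\]
Adding these corrections for all $l$ to $u^{in}$ gives $u^{as}$. \qed

\section{Justification of the construction}

\subsection{The Carleman estimate.}

Let $\psi\in H^2$ vanish on $\Gamma$ and near the ends of a finite piece of tube. Put
\[
\varphi=e^{\tau w}\psi,\qquad\mathsf E=\|e^{\tau w}P\psi\|,\qquad\mathsf M=\tau\|\varphi\|+\|\nabla\varphi\|,
\]
with $L^2$-norms. The usual elliptic estimate gives
\begin{equation}\label{H2}
\mathsf N:=\|\varphi;H^2\|+\tau\mathsf M\le C(\mathsf E+\tau\mathsf M).
\end{equation}
The following estimate is classical for real coefficients. We include a proof because ours are complex.

\begin{lemma}\label{car}
If $w$ is pseudoconvex, $\|\bj-\mathrm{id};C^{10}\|\le\varepsilon_0$ with small $\varepsilon_0$, and $\tau$ is large, then
\[
\tau\mathsf M^2\le C\mathsf E^2+C\tau\int_{\Gamma\cap\{b<0\}}|\partial_t\varphi|^2 .
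\]
The constants are stable under small changes of $w$ in $C^4$.
\end{lemma}

\pf By density we may take $\varphi$ smooth. Up to terms of norm $O(\mathsf M)$, the function $e^{\tau w}P\psi$ equals $(\nabla-\tau\nabla w)\cdot G(\nabla-\tau\nabla w)\varphi=(P_++P_-)\varphi$, where $P_+$ is formally symmetric and $P_-$ is antisymmetric. When $G$ is the identity matrix, these operators are
\[
A_0=\Delta+\tau^2|\nabla w|^2,\qquad B_0=-2\tau\nabla w\cdot\nabla-\tau\Delta w .
\]
Integration by parts gives
\[
2\Re(A_0\varphi,B_0\varphi)=4\tau\!\int\!\big(w''(\nabla\varphi,\nabla\overline\varphi)+\tau^2w''(\nabla w,\nabla w)|\varphi|^2\big)+2\tau\!\int_\Gamma\! b|\partial_t\varphi|^2+O(\mathsf M^2).
\]
Let $m=w''(e,e)-c$ with small $c>0$. Then $w''(e',e')+m>0$ and $w''(e,e)-m>0$. We add and subtract
\[
-4\tau\Re(A_0\varphi,m\varphi)=4\tau\int m\big(|\nabla\varphi|^2-\tau^2|\nabla w|^2|\varphi|^2\big)+O(\mathsf M^2),
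\]
and we use $B_0\varphi$ to control $\nabla w\cdot\nabla\varphi$. For a large constant $C_1$ this yields
\begin{equation}\label{c0}
\frac{C_1}\tau\big(\|A_0\varphi\|^2+\|B_0\varphi\|^2\big)+2\Re(A_0\varphi,B_0\varphi)\ge c\tau\mathsf M^2+2\tau\int_\Gamma b|\partial_t\varphi|^2 .
\end{equation}

For general $G$, the norms of $(P_+-A_0)\varphi$ and $(P_--B_0)\varphi$ are $O(\varepsilon_0\mathsf N)$. Since $G\bn=\bn$ and $\varphi=0$ on $\Gamma$,
\[
2\Re(P_+\varphi,P_-\varphi)=\Re([P_+,P_-]\varphi,\varphi)-\Re\int_\Gamma P_-\varphi\,\partial_t\overline\varphi,
\]
and $P_-\varphi=(-2\tau b+O(\varepsilon_0))\partial_t\varphi$ on $\Gamma$. The operator $[P_+,P_-]-[A_0,B_0]$ has order three in $(\nabla,\tau)$ and coefficients $O(\varepsilon_0)$. One integration by parts and the trace inequality give
\[
\Re(P_+\varphi,P_-\varphi)=\Re(A_0\varphi,B_0\varphi)+O(\varepsilon_0\mathsf N\mathsf M).
\]
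Expand $\|(P_++P_-)\varphi\|^2$ and use $1\ge2C_1/\tau$. We see that the left-hand side of (\ref{c0}) is at most
\[
C\big(\mathsf E^2+\mathsf M^2+\varepsilon_0\mathsf N\mathsf M+\varepsilon_0^2\tau^{-1}\mathsf N^2\big).
\]
By (\ref{H2}), the terms other than $\mathsf E^2$ are absorbed for small $\varepsilon_0$ and large $\tau$. \qed

\subsection{The problem in an amplifier.}

\begin{lemma}\label{solve}
For an admissible pair and $F\in L^2(Q)$ there are $v\in H^2(Q)$ and trigonometric polynomials $g_l$ with frequencies in $\tau\mathcal Z_l$ such that
\[
Pv=F,\qquad v|_\Gamma=\sum_l\chi_lg_le^{\tau\Phi^\flat},\qquad\|v\|_2+\tau^2\sum_l\|g_l;L^2\|\le C\tau^4\|F\|_0 .
\]
\end{lemma}

\pf We work in a slightly longer tube and extend $F$ by zero. For $\psi$ as above, Green's formula reads
\[
\int(vP\psi-\psi Pv)\mathcal J\,dx=-\int_\Gamma v\,\partial_t\psi\,\mathcal J'\,dx',
\]
with a nonvanishing density $\mathcal J'$. Put $O_l=\chi_le^{\tau\Phi^\flat}\mathcal J'\partial_t\psi$ and $o_l(\xi)=\int O_le^{i\xi x'}dx'$. Lemma \ref{car} gives $\mathsf M\le C\mathsf E+C\sum\|O_l\|$.

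By (\ref{H2}), $\|O_l;H^{1/2}\|\le C(\mathsf E+\tau\mathsf M)$. So the frequencies $|\xi|>\tau^3$ contribute at most $C(\mathsf E+\tau^{-1/2}\mathsf M)$ to $\|O_l\|$.

If $|\xi|\le\tau^3$ and $\xi\notin\tau\mathcal Z_l$, insert into Green's formula the function $v_\xi$ of Lemma \ref{layer} with the amplitude $\chi_l$. This gives $|o_l(\xi)|\le C(\mathsf E+\tau^{-64}\mathsf M)$. There are $O(\tau^6)$ such frequencies. Absorbing the terms with $\mathsf M$, we obtain
\[
\mathsf M\le C\tau^3\mathsf E+C\Big(\sum_l\sum_{\xi\in\tau\mathcal Z_l}|o_l(\xi)|^2\Big)^{1/2}.
\]

Thus $\int F\psi\mathcal J\,dx$ is a linear functional of $e^{\tau w}P\psi$ and of the numbers $o_l(\xi)$, $\xi\in\tau\mathcal Z_l$, with norm at most $C\tau^2\|F\|_0$. The Hahn--Banach theorem provides $v$ and $g_l$, with $\|v\|_0+\sum\|g_l\|\le C\tau^2\|F\|_0$, which solve the stated problem in the sense of Green's formula. Local elliptic regularity up to $\Gamma$ gives the $H^2$-estimate in $Q$, at the cost of a factor $\tau^2$. \qed

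\begin{lemma}\label{block}
Let $\tau$ be large, $(\bj,H)$ admissible and $\|F\|_0\le\tau^{-200}$. There are a function $v$ and polynomials $H'_l$ with frequencies in $\tau\mathcal Z_l^+$, depending continuously on the data, such that
\[
\|v\|_2\le1,\qquad|\widehat{H'_l}(\xi)|\le|\xi|^{-100}.
\]
If $H'_l=H_{l,\tau}$ for all $l$, then $u=u^{as}+v$ satisfies $Pu=F$ in $Q$ and $u=0$ on $\Gamma$.
\end{lemma}

\pf On pairs $(v,H')$, with the frequencies of $H'_l$ in $\tau\mathcal Z_l^+$, consider
\[
\mathcal T(v,H')=\Big(Pv,\ v|_\Gamma+\sum_l\chi_l^+H'_l\mathcal N_l\Big).
\]
We use the norms $\|\cdot\|_2$ and $L^2$ for the arguments and $\|\cdot\|_0$ and $\|\cdot\|_{3/2}$ for the values. We claim that $\mathcal T$ has a right inverse of norm $O(\tau^6)$.

Extending the boundary datum reduces the problem to a zero datum and costs a factor $\tau^2$. Apply Lemma \ref{solve}. The functions $-\chi_lg_l/(\tau n_l)$, used in place of $H'_l$, would cancel the resulting trace exactly. Let $H'_l$ be their projections onto the frequencies $\tau\mathcal Z_l^+$. Since $\chi_l/n_l\in\mathcal S$ and $\mathcal Z_l$ has a positive distance from the complement of $\mathcal Z_l^+$, the projection error is smaller than any power of $\tau$, in every $C^k$. Iteration removes this error and proves the claim.

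We use the right inverse $\mathcal T^*(\mathcal T\mathcal T^*)^{-1}$. It has the smallest norm, and it depends continuously on the data after conjugation by $e^{\tau w}$. Define $(v,H')$ by applying it to
\[
\Big(F-Pu^{as},\ \sum_l\chi_l^+H_{l,\tau}\mathcal N_l-u^{as}|_\Gamma\Big).
\]
By Lemma \ref{as}, both $v$ and $H'$ are $O(\tau^{-124})$. This gives the required bounds, because $|\xi|\le2\tau/c_1$ on $\tau\mathcal Z_l^+$. Finally, $Pu=F$ and $u|_\Gamma=\sum\chi_l^+(H_{l,\tau}-H'_l)\mathcal N_l$. \qed

\subsection{The problem in a resonator section.}

A wave of very high frequency can pass the resonator without any tuning. Near $\overline\Omega$ put
\[
\rho_\bullet=-z+\epsilon\,\kappa\big((R_\bullet-r)/\epsilon\big)+\epsilon\,\chi(x)|x-x_0|^2 .
\]
Here $\kappa$ is smooth, vanishes on $[1,\infty)$ and has $\kappa'(0)=2$, and $\chi$ is a cut-off function equal to $1$ near $x_0$. For small $\epsilon$ we have $|\rho_\bullet+z|<1/4$ and $\partial_t\rho_\bullet>0$ on $\partial\Omega$. Also $\nabla\rho_\bullet\ne0$, since in the layer near $\partial\Omega$ this gradient has a nonzero radial component unless it equals $-e_3$.

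For a large constant $C$, the weight $w_\bullet=e^{C\rho_\bullet}$ is pseudoconvex, has $b>0$ everywhere, and is strictly convex near $x_0$. After decreasing $\sigma_0$, the same is true in all the tubes $\Pi[R_\sigma]$, $|\sigma|\le\sigma_0$. These choices do not involve the length of the outlets.

\begin{lemma}\label{pass}
Fix $\ell>z_0$. Let $R$ be real and sufficiently close in $C^{10}$ to some $R_\sigma$ on $|z|\le\ell+4$. Consider $\Pi[R]\cap\{|z|<\ell+3\}$ with the weight $w_\bullet$. For $\tau\ge\tau(\ell)$ and real $F$ there is a real $v$, depending continuously on $R$ and $F$, such that
\[
(\Delta+\lambda)v=F,\qquad v|_\Gamma=0,\qquad v(x_0)=0,\qquad\|v\|_2\le\tau^7\|F\|_0 .
\]
\end{lemma}

\pf Lemma \ref{car} applies in $\Pi[R]$, with uniform constants and without a boundary term. The duality argument above solves the problem without the condition at $x_0$, with the bound $C\tau^4$.

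Take $\zeta=\tau\nabla w_\bullet(x_0)+i\xi$, where $\xi\perp\nabla w_\bullet(x_0)$ and $|\xi|^2=\tau^2|\nabla w_\bullet(x_0)|^2+\lambda$. The function $\Re e^{\tau w_\bullet(x_0)+\zeta\cdot(x-x_0)}$ solves the homogeneous equation. Cut it off near $x_0$. By strict convexity its norm $\|\cdot\|_2$ is $O(\tau^2)$ and its discrepancy is exponentially small. After correcting the discrepancy, we obtain a solution of the homogeneous problem with value $(1+o(1))e^{\tau w_\bullet(x_0)}$ at $x_0$. Since $H^2\subset C$, subtracting a multiple of it achieves $v(x_0)=0$ with the bound $C\tau^6$. The solution of minimal norm depends continuously on the data. \qed

\subsection{The chain of weights.}

Let $\ell$ and the integer $N$ be large, and put $L=2\ell+NL_Q+3$. Define the $L$-periodic function $R^0_\sigma$ to be $R_\sigma$ for $|z|\le\ell$, followed by $N$ amplifiers starting at $z=\ell,\ \ell+L_Q,\dots$. The reference tube is $\Pi^0=\Pi[R_0^0]$, with the same collar cut-off in all amplifiers.

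We cover $\Pi^0$ by blocks. Block $0$ is $\{z<\ell+3\}$. Blocks $\nu=1,2,\dots$ are the consecutive amplifiers and resonator sections $\{|z-kL|<\ell+3\}$, $k\ge1$, to its right. Neighbouring blocks overlap in a straight cylinder of length $3$, on which we use the local coordinate $z\in[0,3]$.

Let $X_\nu(z)$ be a cut-off function for block $\nu$. It rises from $0$ to $1$ inside the part $0<z<1$ of the left overlap, and falls to $0$ inside the part $2<z<3$ of the right overlap. The function $X_0$ has only the right transition.

For $\nu\ge1$ let $w_\nu$ be the weight of the block, transferred to $\Pi^0$. We choose numbers $A_\nu,\tau_\nu>0$ so that $W_\nu=A_\nu e^{\tau_\nu w_\nu}$ satisfy, in each overlap,
\begin{equation}\label{take}
W_{\nu+1}\le e^{-c\tau_\nu}W_\nu\quad(0\le z\le1),\qquad W_\nu\le e^{-c\tau_\nu}W_{\nu+1}\quad(2\le z\le3).
\end{equation}
Between two amplifiers this is possible with $\tau_{\nu+1}=q\tau_\nu$, by (b). At the two other kinds of junction, the minimum of $w_\nu$ on $0\le z\le1$ exceeds its maximum on $2\le z\le3$. There (\ref{take}) holds with a sufficiently small ratio $\tau_{\nu+1}/\tau_\nu$, equal to $q'$ or $q''$, and a suitable $A_{\nu+1}$. These ratios and the corresponding $c$ depend on $\ell$ but not on $N$.

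Over one period $\tau_\nu$ is multiplied by $q'q''q^{N-1}$. We take $N$ so large that this factor exceeds $4/c_1^2$. Then the sets $\tau_\nu\mathcal Z_l^+$ belonging to one amplifier in different periods are disjoint. By increasing $N$ we can also make all $\tau_\nu$ with $\nu\ge N$ as large as we please.

The parameters are chosen in the following order, the numbers $a_*$ and $T$ being introduced below:
\[
\text{amplifier},\quad\varepsilon_0,\quad a_*,\quad\tau_1,\quad\text{resonator and }\lambda,\quad\sigma_0,\quad\ell,\quad N,\quad T .
\]
We put $C_0=1+\max_{\overline Q}|w|$, apply Lemma \ref{res} with $\mu_*=3C_0\tau_1$, and set $A_0=1$, $A_1=e^{-\mu\ell}$.

\subsection{The analytic surface.}

For every amplifier block $\nu$ and every $l$, let $H_{\nu,l}$ be a polynomial with frequencies in $\tau_\nu\mathcal Z_l^+$ and $|\widehat H_{\nu,l}(\xi)|\le|\xi|^{-100}$. For a given amplifier, $H_l$ denotes the sum of the $H_{\nu,l}$ over all blocks which are its translates by multiples of $L$. With a small $a_*>0$, define the real functions
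\begin{equation}\label{h}
h_{\nu,l}(x')=2\Re\sum_\xi\widehat H_{\nu,l}(\xi)\,e^{a_*\xi Y_l}\,e^{i\xi x'} .
\end{equation}
Their coefficients are $O(e^{-a_*c_1\tau_\nu/2})$.

Fix cut-off functions $\chi_l^1$ and $\chi_l^2$ such that $\chi_l^1=1$ on $D_l^+$ and $\chi_l^2=1$ near $\operatorname{supp}\chi_l^1$. The supports of the $\chi_l^2$ are disjoint and lie inside the slabs, where $R_Q$ is analytic. Let $\mathsf g_T(x')=(T/\pi)e^{-Tx'\cdot x'}$. The surface of our waveguide is given by
\begin{equation}\label{R}
R=\mathsf g_T*R_\sigma^0+\sum_{\nu,l}\operatorname{per}\big((\mathsf g_{T\tau_\nu}*\chi_l^2)\,h_{\nu,l}\big).
\end{equation}
Each product is placed at the position of block $\nu$, and $\operatorname{per}$ denotes summation over all translations by $2\pi\mathbb Z\times L\mathbb Z$.

Let $\bj_0(x')=(R\cos\theta,R\sin\theta,z)$. In an amplifier put
\[
\bj_a(x')=\bj_0\Big(x'+a\sum_l\chi_l^1(x')Y_l\Big),\qquad|\Re a|\le a_*,\quad|\Im a|\le a_*,
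\]
and let $P_a$ be the corresponding operator (\ref{P}).

\begin{lemma}\label{surf}
Let $a_*$ be small, and let $\tau_1$ and $T$ be large. The following holds uniformly in $\sigma$ and the $H_{\nu,l}$.
\begin{enumerate}
\item[(i)] $R$ is periodic and real-analytic. As $T\to\infty$, it tends to $R^0_\sigma$ in $C^{10}$ on the sets $|z-kL|\le\ell+4$.
\item[(ii)] In every amplifier $\|\bj_a-\mathrm{id};C^{10}\|\le\varepsilon_0$. The map $a\mapsto\bj_a\in C^{10}$ is continuous in the closed square and holomorphic inside it.
\item[(iii)] The pair $(\bj_{ia_*},H)$ is admissible, with bounds depending only on the amplifier and $a_*$.
\end{enumerate}
\end{lemma}

\pf For $|\Im x'|\le\iota$, the terms of (\ref{R}) with index $\nu$ are bounded by
\[
C\exp\big(\tau_\nu(T\iota^2+2\iota/c_1-a_*c_1/2)\big).
\]
So for small $\iota$ the series converges uniformly in a complex strip, and $R$ is analytic.

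The real derivatives of $\mathsf g_{T\tau}*\chi_l^2$ are bounded independently of $T\tau$. At a complex point whose real part has distance $d$ from the set where $\chi_l^2$ is not locally constant, this function differs from $0$ or $1$ by at most
\[
C\exp\big(T\tau(|\Im x'|^2-d^2/2)\big).
\]
Moreover, $|h_{\nu,l}|\le e^{C\tau_\nu}$ for $|\Im x'|\le1$. This proves the rest of (i).

Fix a small complex neighbourhood of $\operatorname{supp}\chi_l^1$. In it $\mathsf g_T*R_\sigma^0\to R_Q$ uniformly, as one sees by shifting the contour of integration within the domain of analyticity of $R_Q$. By the last estimate, in this neighbourhood
\[
R=R_Q+\sum_\nu h_{\nu,l}+\text{(a holomorphic function tending to $0$ as $T\to\infty$)},
\]
wherever the sum converges. The sum runs over the translates of the given amplifier.

For real $x'$, $|\Im a|\le a_*$ and $0\le\chi\le1$, the inequality $\xi Y_l<0$ gives
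\[
\big|e^{a_*\xi Y_l}e^{\pm i\xi(x'+a\chi Y_l)}\big|\le1 .
\]
Hence the sum converges in $C^{10}$ on each of our contours, uniformly in $a$, and its norm is at most $C\sum_{|\xi|\ge c_1\tau_1/2}|\xi|^{-90}$. Thus $\|\bj_a-\mathrm{id};C^{10}\|\le Ca_*+C\tau_1^{-80}+o(1)$, which proves (ii).

Finally, on $D_l^+$ formula (\ref{h}) gives
\[
\sum_\nu h_{\nu,l}(x'+ia_*Y_l)=H_l(x')+\sum_\xi\overline{\widehat H_l(\xi)}\,e^{2a_*\xi Y_l}e^{-i\xi x'} .
\]
The last sum has exponentially decaying coefficients, so all its derivatives are uniformly bounded. This proves (iii), with $\br_l$ the radial vector at the complex point $x'+ia_*Y_l$. \qed

The next lemma brings us back from the complex surface to the real one.

\begin{lemma}\label{back}
Let $u\in H^1_0(Q)$, and let $F=P_{ia_*}u\in L^2(Q)$ be supported in the two overlaps. Then the solution $\tilde u\in H_0^1(Q)$ of $P_0\tilde u=F$ coincides with $u$ in the overlaps, and $\|\tilde u;H^1\|\le C\|F;L^2\|$.
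\end{lemma}

\pf Since $\lambda\le2<M_1/(1.1)^2$ and $\varepsilon_0$ is small, the forms of all the operators $-\mathcal JP_a$ are coercive on $H_0^1(Q)$. So $u_a=P_a^{-1}F$ is continuous in the closed square and holomorphic inside it. For real $a$ the map $\Psi_a$ is a diffeomorphism onto the same real domain as $\Psi_0$, and it agrees with $\Psi_0$ in the overlaps. There $u_a$ is therefore independent of real $a$. By analytic continuation it is independent of all $a$. \qed

From now on $P$ denotes the real operator defined by $\bj_0$ on the whole of $\Pi^0$.

\subsection{The problem in the first block.}

\begin{lemma}\label{first}
For large $\ell$, any $N$, and then large $T$, the operator $B$ in $\Pi[R]$ is invertible. Furthermore, let $F_0$ be real, supported in $\ell\le z\le\ell+1$, with $\|F_0;L^2\|\le A_1e^{C_0\tau_1}$. Then there are $c\in\mathbb R^{J+1}$ and a real $v_0\in H^2$ in block $0$, vanishing on its lateral surface and depending continuously on the data, such that
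\begin{equation}\label{v0}
Pv_0-\sum_{k<0}(v_0,\Xi_k)\Xi_k=F_0+\sum c_i\mathsf f_i,\qquad(v_0,\Xi_0)=1,
\end{equation}
\begin{equation}\label{v0est}
|c-\sigma|\le\sigma_0,\qquad\|v_0;H^1(\ell+2<z<\ell+3)\|\le A_1e^{-C_0\tau_1}.
\end{equation}
\end{lemma}

\pf Continue the tube to the right by the straight cylinder, cutting off $R-1$ between $z=\ell+3$ and $z=\ell+4$. We solve (\ref{v0}) in $\mathcal V^2\times\mathbb R^{J+1}$. First we replace $R$ by $R_\sigma^0$ on the resonator sections, again by means of cut-off functions.

Take a partition $\sum\theta_j(z)^2=1$ whose transitions lie in the straight outlets and have first and second derivatives $O(1/\ell)$. Each $\theta_j$ belongs to one resonator or to one chain of amplifiers, and the last one equals $1$ for $z\ge-z_0-1$. The corresponding model problems are uniformly invertible. For the resonator at the origin this is (\ref{iso}). For the other resonators it is the invertibility of $-P_\sigma+(\cdot,\Xi)\Xi$. For a chain of amplifiers continued by straight cylinders it follows from $\lambda\le2<M_1/(1.2)^2$.

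Gluing the inverses with the $\theta_j$ gives a left and right inverse up to an error $O(1/\ell)$. Thus (\ref{v0}) is uniquely solvable, with bounds independent of $\ell$ and $N$. For $F_0=0$ we get $|c-\sigma|\le\sigma_0/4+O(1/\ell)$. The same gluing on the whole periodic tube shows that $B$ is invertible.

To treat $F_0$, expand it in the eigenfunctions of the disc and solve $v_j''-\mu_j^2v_j=F_{0,j}$ by
\[
v_j=\int_z^\infty\frac{\sinh\mu_j(s-z)}{\mu_j}F_{0,j}(s)\,ds\quad(j\le J),\qquad
v_j=-\int\frac{e^{-\mu_j|z-s|}}{2\mu_j}F_{0,j}(s)\,ds\quad(j>J).
\]
This gives a solution $v_F$ in the straight cylinder. For $z\ge\ell+2$ only the modes $j>J$ are present. So the $H^1$-norm of $v_F$ on $\ell+2<z<\ell+3$ is at most $Ce^{-\mu_*}\|F_0\|\le\frac13A_1e^{-C_0\tau_1}$, with an absolute constant $C$.

Cut off $v_F$ to the left between $z=z_0+1$ and $z=z_0+2$. The resulting discrepancy is $O(e^{(\mu_J-\mu)\ell})$, which tends to $0$ as $\ell\to\infty$. The rest of $v_0$ solves (\ref{v0}) with this discrepancy in place of $F_0$. It is bounded in $\mathcal V^2$, so in the overlap it is $O(e^{-\mu'\ell})=o(A_1)$. Thus (\ref{v0est}) holds, with room to spare, for large $\ell$.

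With $\ell$ and $N$ fixed, restoring $R$ changes the operators by $o(1)$ in norm as $T\to\infty$, by Lemma \ref{surf}(i). All conclusions persist. \qed

\subsection{The fixed point.}

The unknowns are the vector $\sigma$ with $|\sigma|\le\sigma_0$, the polynomials $H_{\nu,l}$, and real functions $v_\nu$ on the blocks $\nu\ge1$ with $\|v_\nu\|_2\le1$. The norm on block $\nu$ uses $\tau_\nu$ and $w_\nu$. We take $e^{-\tau_\nu w_\nu}v_\nu$ as the actual variable and give it the topology of $H^1$. In the product topology, the unknowns then range over a convex compact set.

Given the unknowns, define $R$ by (\ref{R}). Let $F_\nu$ be the sum of the functions
\[
-A_\nu^{-1}A_{\nu\pm1}[P,X_{\nu\pm1}]v_{\nu\pm1},
\]
each restricted to the overlap of block $\nu\pm1$ with block $\nu$. For $\nu=0$ only the upper sign occurs. The function $F_0$ satisfies the hypothesis of Lemma \ref{first}, and we take $v_0$ and $c$ from that lemma.

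By (\ref{take}) and (\ref{v0est}), $\|F_\nu\|_0\le\tau_\nu^{-200}$ for all $\nu\ge1$. At the first junction and between amplifiers this follows from the choice of $\tau_1$. At the other junctions it follows from the choice of $N$. Note also that $X_\nu=1$ on the support of $F_\nu$.

We define new values of the unknowns as follows.
\begin{itemize}
\item The new $\sigma$ is $\sigma-c$.
\item In a resonator section, the new $v_\nu$ is the solution from Lemma \ref{pass} with right-hand side $F_\nu$, transferred to $\Pi^0$.
\item In an amplifier, apply Lemma \ref{block} to $(\bj_{ia_*},H)$, $\tau_\nu$ and $F_\nu$. The new $v_\nu$ is $\Re v$, and the new $H_{\nu,l}$ is $H'_l$.
\end{itemize}
The cited lemmas show that this map sends the set into itself. It is continuous. Indeed, the series defining the surfaces and the approximate solutions converge uniformly in the unknowns, and the commutators $[P,X_\nu]$ have order one. By the Schauder--Tychonoff theorem it has a fixed point.

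At the fixed point $c=0$. Put $u_\nu=X_\nu v_\nu$ in block $0$ and in the resonator sections. In an amplifier we have $H'_l=H_{\nu,l}=H_{l,\tau_\nu}$, because the frequency sets of different periods are disjoint. So Lemma \ref{block} gives an exact solution $u^{as}+v$ on the complex surface. Apply Lemma \ref{back} to $X_\nu(u^{as}+v)$, and let $u_\nu$ be the real part of the resulting function $\tilde u$. In the overlaps $u^{as}=0$, so there $u_\nu=X_\nu v_\nu$. Hence, in every block $\nu\ge1$,
\[
Pu_\nu=F_\nu+[P,X_\nu]v_\nu,\qquad\|A_\nu u_\nu;H^1\|\le C\tau_\nu\max W_\nu .
\]
Each $u_\nu$ vanishes on the lateral surface and near the ends of its block, and we extend it by zero.

The maximum of $W_{\nu+1}$ is attained in the part $0\le z\le1$ of its left overlap. By (\ref{take}), $\max W_{\nu+1}\le e^{-c\tau_\nu}\max W_\nu$. Since $\tau_\nu$ grows geometrically from period to period, the series
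\[
u=\sum_{\nu\ge0}A_\nu u_\nu
\]
converges in $H_0^1(\Pi^0)$ and has the decay stated in Theorem \ref{tech}.

In $Pu$ the commutators cancel the terms $A_\nu F_\nu$, by the definition of $F_\nu$. Passing to $\Pi=\Pi[R]$, we obtain
\[
(\Delta+\lambda)u=\sum_{k<0}(u,\Xi_k)\Xi_k,\qquad(u,\Xi_0)=1,\qquad u(x_0+kLe_3)=0\quad(k\ge1).
\]
For $k\ge1$ the function $u$ solves the homogeneous equation near the support of $\Xi_k$. So $(u,\Xi_k)=0$ by the choice of $\Xi$ in Section \ref{sres}. Therefore $Bu=\Xi_0$ and (\ref{half}) holds. The operator $B$ is invertible by Lemma \ref{first}, and $R$ is real-analytic by Lemma \ref{surf}. This proves Theorem \ref{tech}, and with it Theorem \ref{main}.

\end{document}
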